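# Polynomial-Time Algorithms for Colorful Carathéodory, Tverberg Partitions and Centerpoints via Lazy Scaling

Claude

*Autonomous unpublished manuscript*

**Abstract.** If each of $d+1$ point sets in $\mathbb R^d$ contains the origin in its convex hull, then so does some choice of one point from each set. Bárány and Onn asked in 1997 whether such a choice can be found in polynomial time. We give a Las Vegas algorithm whose expected running time is polynomial in the bit size of the input, with the dimension part of the input. The same guarantee follows for centerpoints and for Tverberg partitions of $n$ points into $\lceil n/(d+1)\rceil$ parts. The algorithm is a random walk on simplex pivots, run under a lazily updated scaling of the sets. The Alexandrov–Fenchel inequality shows both that the walk mixes rapidly and that an outdated scaling is accurate enough to compute its own replacement.

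## 1 Introduction

We study the following search problem. Given finite sets $S_1,\dots,S_{d+1}\subset\mathbb Q^d$ with $0\in\operatorname{conv}S_i$ for every $i$,

$$
\text{find } a_i\in S_i\ \ (i=1,\dots,d+1)\quad\text{such that}\quad 0\in\operatorname{conv}\{a_1,\dots,a_{d+1}\}. \tag{1}
$$

Bárány's colorful Carathéodory theorem [2] guarantees a solution. When the sets coincide, (1) is a linear program. In general it asks for a nonnegative null vector with a nonconvex restriction on its support.

Two central results of discrete geometry reduce to (1). Tverberg's theorem [4] partitions any $n$ points in $\mathbb R^d$ into $\lceil n/(d+1)\rceil$ parts whose convex hulls meet. A common point of the hulls is a *centerpoint*: it has *depth* at least $n/(d+1)$, meaning that every closed halfspace containing it contains that many input points. Centerpoints are the standard affine-invariant analogue of the median.

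The usual proofs give finite algorithms without polynomial bounds. Bárány and Onn [3] raised the question of the complexity of (1), and the problem is known to lie in PPAD $\cap$ PLS [6]. The polynomial-time algorithms known to us either relax the conclusion or assume a well-conditioned input.

### 1.1 Our contributions

**Main results.** Let $L$ be the bit size of the input. We prove the following in Theorem 2.

1. **Colorful Carathéodory.** Problem (1) can be solved exactly in expected time $\operatorname{poly}(L)$.
2. **Tverberg partitions and centerpoints.** A Tverberg partition into $\lceil n/(d+1)\rceil$ parts, and a centerpoint common to their hulls, can be computed in expected time $\operatorname{poly}(L)$.

Both statements hold for every rational input, and the output is always correct. The bounds are weakly polynomial, and we have not optimized their exponents.

| Problem | Algorithm | Guarantee | Time |
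|---|---|---|---|
| (1) | [3] | exact | polynomial in $L$ and a condition number |
| (1) | [7] | up to $\lceil\epsilon d\rceil$ points per set | polynomial for fixed $\epsilon$ |
| Tverberg | [8] | $\Omega(n/d^2)$ parts | $n^{O(\log d)}$ |
| Tverberg | [9] | $n/\operatorname{poly}(d)$ parts | polynomial |
| Centerpoint | [10] | depth $\Omega(n/d^2)$ | polynomial |
| Centerpoint | [11] | depth $\Omega(n/d)$, up to distance $\epsilon$ | $\operatorname{poly}(n,d,1/\epsilon)$ |
| All three | **Theorem 2** | **exact** | **expected $\operatorname{poly}(L)$** |

*Table 1: Comparison with the earlier work known to us, the latest of which dates from 2024.*

**Techniques.** Our scaling resembles that of the interior-point trust-region method of Su, Zhang, Huang, Li and Ye [1]. Their method works in coordinates scaled by the size of the iterate, but lets the scaling fall out of date. A scaling that is correct up to a multiplicative error still gives exactly feasible steps, so only the entries that have drifted need refreshing.

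We keep one scale per set, and the role of the iterate is played by a distribution over solutions, weighted by their determinants. The scale of a set measures its typical coefficient under this distribution. The argument has three parts.

First, we sample solutions of a randomly perturbed instance by pivoting. A suitable choice of pivot rates gives a Markov chain with spectral gap at least one. The perturbation bounds the number of pivots per unit time.

Second, if the scales are correct within a factor of four, perturbations of inverse-polynomial size barely change the quantities to be estimated. This gives a trust region in which the old scales can be used to compute new ones. We begin with large artificial vectors that make the instance trivial, and shrink them while tracking the scales.

Third, a sample for the perturbed instance gives a solution of the unperturbed instance with a random right-hand side. We move this right-hand side to the required one by exact pivots. Each halving of the distance costs polynomially many pivots in expectation.

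**Paper organization.** Section 2 defines a weighted count of solutions. Section 3 develops the sampler. Section 4 gives the scaling algorithm and proves the main results.

**Notation.** We assume $d\ge2$, since $d=1$ is immediate. A list of vectors is identified with the matrix having those columns. The unit vectors are $e_1,\dots,e_d$, and $\operatorname{cone}$ denotes the closed conical hull.

### 1.2 Related work

**Colorful linear programming.** Pivoting methods for (1) appear in [3, 12]. The reduction from Tverberg's theorem is due to Sarkaria [5], in the form given in [3]. The invariance in Lemma 1 is the balancing argument of tropical geometry [13].

**Sampling and mixed volumes.** Learning auxiliary weights along an annealing schedule is the method of Jerrum, Sinclair and Vigoda for the permanent [14]. Our scales correspond to their hole weights. The spectral reading of the Alexandrov–Fenchel inequality goes back to Hilbert, and its form on weighted graphs is developed by Shenfeld and van Handel [15]. Lemma 4 is a determinantal inequality of Shephard's type [17].

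**Randomized path following.** Spielman and Teng [18] bound pivot counts under perturbation, and Kelner and Spielman [19] combine perturbation with rescaling. Beltrán and Pardo [20] analyze homotopies from an equidistributed starting solution. Malajovich [21] bounds traversals of tropical curves by integral geometry. Our change of coordinates is a barycentric spanner [22].

## 2 Preliminaries

### 2.1 Colors and weighted degree

**Definition 1.** A *color* is a finite list $C$ of vectors $a\in\mathbb R^d$ with weights $m_a>0$ such that $\sum_{a\in C}m_aa=0$. Weights equal one unless stated otherwise.

We write $C+C'$ for concatenation and $tC$ for multiplication of the weights by $t$. Put $[y]=(y,-y)$ and $G=[e_1]+\dots+[e_d]$. The color $C*\xi$ replaces each entry $a$ by the two entries $a\pm\xi$, each of weight $m_a/2$.

A *transversal* $B$ of some colors takes one entry from each, and $m(B)$ is the product of their weights. Given $d$ colors, a *basis* is a linearly independent transversal of all of them. A *wall* is a linearly independent transversal of $d-1$ of them. A point is *generic* if it lies in the span of no wall. For generic $q$, define the *degree*

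$$
V(C_1,\dots,C_d)=\sum_{\text{bases }B:\ q\in\operatorname{cone}B}m(B)\,|\det B|. \tag{2}
$$

**Lemma 1.** *The sum (2) is the same for all generic $q$. For arbitrary $q$, the sum over bases whose cones contain $q$ in their interior is at most $V$.*

*Proof.* Join two generic points by a path that crosses the wall hyperplanes one at a time and avoids the span of any $d-2$ entries. At a crossing, group the cones entered or left by the wall $W$ whose cone contains the crossing point. If $W$ misses color $i$, its group changes the sum by $\pm m(W)\sum_{a\in C_i}m_a\det(W,a)=0$. For the second claim, move $q$ to a nearby generic point. ∎

Thus $V$ is symmetric, and additive and positively homogeneous in each color. It is at least $m(B)|\det B|$ for every basis $B$. Also $V([y_1],\dots,[y_d])=|\det(y_1,\dots,y_d)|$. For a list $\mathcal R$ of $d-1$ colors and almost every line $\ell$ parallel to $a\ne0$, definition (2) gives

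$$
\sum_{\text{walls }W\text{ of }\mathcal R:\ \ell\,\cap\,\operatorname{cone}W\neq\emptyset}m(W)\,|\det(W,a)|=V([a],\mathcal R). \tag{3}
$$

Write $C\preceq C'$ if $V(C,\mathcal R)\le V(C',\mathcal R)$ for every $\mathcal R$.

**Lemma 2.** *Let $C$ have total weight $M$, and let $a\in C$. For all $y,\xi\in\mathbb R^d$,*

$$
m_a[a]\preceq C,\qquad [y]\preceq\|y\|_\infty G,\qquad C\preceq C*\xi\preceq C+\tfrac M2[\xi].
$$

*Proof.* Fix $\mathcal R$. Let $F_q(a)$ be the sum of $m(W)|\det(W,a)|$ over its walls with $q\in\operatorname{cone}(W,a)$. This function is positively homogeneous, and $V(C,\mathcal R)=\sum_am_aF_q(a)$ for generic $q$. For fixed $a,a'$ and almost every $q$,

$$
F_q(a)+F_q(a')-F_q(a+a')=V\big((a,a',-a-a'),\mathcal R\big)-V([a+a'],\mathcal R).
$$

The right side does not depend on $q$. Moving $q$ far in direction $-(a+a')$ makes $F_q(a+a')=0$, so both sides are nonnegative. Hence, for almost every $q$, the function $F_q$ is subadditive on any prescribed finite set of vectors.

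Apply subadditivity to $-m_aa=\sum_{a'\ne a}m_{a'}a'$ for the first claim, and to $\pm y=\pm\sum_ly_le_l$ for the second. For the third, apply it to $2a=(a+\xi)+(a-\xi)$ and to $a\pm\xi$. ∎

### 2.2 Mixed volumes

For a polytope $K$, let $h_K$ be its support function and $K^u$ its face in direction $u$. We use the following classical facts.

**Proposition 1** ([16, Sections 1.7, 2.4, 5.1, 7.3]). *The mixed volume $\operatorname{MV}$ of $n$ polytopes in Euclidean $n$-space is symmetric, multilinear and translation invariant. Moreover:*

1. *It is positive exactly when one can choose a segment in each polytope so that the directions are linearly independent. Otherwise it is zero.*
2. *$\operatorname{MV}(K_1,\dots,K_n)=\frac1n\sum_uh_{K_1}(u)\operatorname{MV}(K_2^u,\dots,K_n^u)$, where $u$ ranges over unit vectors and the mixed volumes on the right are $(n-1)$-dimensional.*
3. *$h_{K^u}(y)$ equals the directional derivative $h_K'(u;y)$, and $(K^u)^y=K^{u+ty}$ for small $t>0$.*
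4. *(Alexandrov–Fenchel) $\operatorname{MV}(K,K',\mathcal P)^2\ge\operatorname{MV}(K,K,\mathcal P)\operatorname{MV}(K',K',\mathcal P)$ for any list $\mathcal P$ of $n-2$ polytopes.*

Every continuous, positively homogeneous, piecewise linear function is a difference of support functions of polytopes. We extend $\operatorname{MV}$ to these functions by linearity.

## 3 Random Pivoting on Perturbed Colors

Let $D_1,\dots,D_{d+2}$ be colors with total weights $M_i$. Assume that each has at least two entries, that one has at least three, and that they are in *general position*: any $d$ entries of distinct colors are linearly independent. Let $V_{ik}>0$ be the degree of the colors other than $i$ and $k$.

A *vertex* $v$ is a transversal of $d+1$ colors that has a positive linear dependence. By Cramer's rule, one such dependence $z_v$ gives the entry $a$ the coefficient $|\det(v\setminus a)|$. Write $z_v(k)$ for the coefficient of color $k$, which is zero if $v$ misses $k$, and put $h_v=\sum_kz_v(k)$.

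Suppose $v$ misses color $i$, and add an entry $a\in D_i$. The nonnegative dependences of $v\cup\{a\}$ form a pointed two-dimensional cone. One extreme ray is spanned by $z_v$. By general position, the other belongs to a vertex $w=w(a)$ containing $a$. We join $v$ and $w$ by an edge. Passing between them is one simplex pivot. Define

$$
c_{vw}=\frac{m(v\cup w)}{|\det(v\cap w)|},\qquad \mu_v=M_i\,m(v)\,h_v,\qquad Z=\sum_v\mu_v .
$$

The *pivot chain* moves from $v$ to a neighbor $w$ at rate $c_{vw}h_vh_w/\mu_v$, in continuous time. It is reversible with stationary law $\mu/Z$. Applying (2) at $q=-a$ for each $a\in D_k$ gives, for $k\ne i$,

$$
\sum_{v\text{ misses }i}m(v)z_v(k)=M_kV_{ik},\qquad\text{and hence}\qquad Z=\sum_{i\ne k}M_iM_kV_{ik}. \tag{4}
$$

Procedure 1 runs this chain on a perturbed instance. Its parameters $\Lambda$ and $t^*$ are set in Proposition 3.

> **Procedure 1: Random Pivoting**
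>
> *Input:* $\eta\in(0,1]$ and unit-weight colors $C_1,\dots,C_{d+1}$, each with at most $d+3$ entries, all in $[-2,2]^d$.
>
> 1. Independently draw $\xi_1,\dots,\xi_{d+1}$ uniformly from $[-\eta,\eta]^d$ and $\xi_{d+2}$ uniformly from $[-1,1]^d$.
> 2. For $\lambda\in(0,1]$, define $D_i=[\xi_i]+\lambda(C_i*\xi_i)$ for $i\le d+1$, and $D_{d+2}=[\xi_{d+2}]$.
> 3. Set $\lambda=2^{-6\Lambda}$. Among the $2(d+2)$ vertices that use only the lists $[\xi_i]$, start at one maximizing $\mu_v$.
> 4. Run the pivot chain for time $t^*$. If $\lambda=1$, return the current vertex. Otherwise set $\lambda\leftarrow\min\{1,(1+\frac1{d+2})\lambda\}$ and repeat this step.

The colors $D_i$ are almost surely in general position, and their graph does not depend on $\lambda$.

### 3.1 Spectral gap of the pivot chain

Let $J$ index all entries of all colors, and let $A:\mathbb R^J\to\mathbb R^d$ have these entries as columns. Let $m^i\in\ker A$ be the weight vector of $D_i$, extended by zeros.

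If $v$ misses $i$, then $\sum_{a\in D_i}m_a\,z_{w(a)}/z_{w(a)}(i)-m^i$ is a dependence supported on $v$, so it is a multiple of $z_v$. Since $z_w(i)=|\det(v\cap w)|$, there is a real $\gamma_v$ with

$$
\sum_{w\sim v}c_{vw}z_w-\gamma_vz_v=m(v)\,m^i. \tag{5}
$$

Let $Q$ be the symmetric matrix with $Q_{vw}=c_{vw}$ on edges, $Q_{vv}=-\gamma_v$, and zeros elsewhere.

**Lemma 3.** *The matrix $Q$ has at most one positive eigenvalue.*

*Proof.* We identify $Q$ with a mixed volume form.

**Step 1: the polytopes.** Let $X$ consist of the vectors of $\ker A$ whose coordinates sum to zero in every color. Its dimension is $n=|J|-2d-2\ge3$. Write $\hat z$ for the projection of $z\in\ker A$ onto $X$ along the span of the $m^i$.

Let $P_i\subset X$ be the polytope with support function $x\mapsto\max_{a\in D_i}(-x_a/m_a)$. Let $\mathcal P$ list each $P_i$ exactly $|D_i|-2$ times. This list has $n-2$ members.

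Every $x\in X$ equals $\hat z$ for a unique $z\ge0$ in $\ker A$ with a zero in each color. The zeros of $z$ in $D_i$ are the maximizers in the definition of $P_i$. The zero patterns divide $X$ into a complete pointed fan $\mathcal F$.

Let $\Sigma$ be the set of $x$ for which $z$ has at most one nonzero coordinate per color. It is the union of the rays through the $\hat z_v$ and the *edge cones* $\operatorname{cone}(\hat z_v,\hat z_w)$ for $v\sim w$. These are cones of $\mathcal F$.

**Step 2: their faces.** For orthonormal $u,y\in X$, let $\omega(u,y)$ be the $(n-2)$-dimensional mixed volume of the faces $(P^u)^y$, $P\in\mathcal P$. We claim that $\omega(u,y)>0$ exactly when $x=u+ty$ is interior to an edge cone for small $t>0$.

If $\omega(u,y)>0$, then $\dim P_i^x\ge|D_i|-2$ for every $i$. So $z$ has at least $|D_i|-1$ zeros in color $i$. Thus $x\in\Sigma$ for all small $t$, which gives one direction.

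Conversely, let $x$ be interior to the cone of the edge $vw$. Then $\dim P_i^x\le|D_i|-2$. The vectors of $X$ orthogonal to the direction spaces of all these faces are the projected dependences of $v\cup w$, which form a plane. The direction spaces therefore span dimension $n-2$. They must be independent and have dimensions exactly $|D_i|-2$, so $\omega(u,y)>0$.

**Step 3: the bilinear form.** Triangulate $\mathcal F$ without adding rays. Extend a vector $\varphi=(\varphi_v)$ to $X$ by assigning $\varphi_v$ to $\hat z_v$, assigning zero to the other rays, and interpolating linearly. Applying Proposition 1(2) twice gives

$$
n(n-1)\operatorname{MV}(\varphi,\psi,\mathcal P)=\sum_u\varphi(u)\sum_{y\perp u}\psi'(u;y)\,\omega(u,y).
$$

The inner sum vanishes for $u\notin\Sigma$. Inside an edge cone it has two opposite terms, which cancel because $\psi$ is linear there. On the ray of $v$ it has one term for each neighbor $w$. That term is a combination of $\psi_v$ and $\psi_w$ with a positive coefficient on $\psi_w$.

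Hence $\operatorname{MV}(\varphi,\psi,\mathcal P)=\varphi^\top Q'\psi$ for a symmetric matrix $Q'$ whose off-diagonal entries are positive on edges and zero elsewhere. The computation also applies when $\psi$ is a linear function on $X$, and then the mixed volume is zero by translation invariance. So for every $v$,

$$
\sum_wQ'_{vw}z_w\in\operatorname{span}\{m^1,\dots,m^{d+2}\},
$$

where the sum includes $w=v$. Read off the coordinates of the color $i$ missed by $v$. They show that $Q'_{v,w(a)}z_{w(a)}(i)$ is proportional to $m_a$. Thus $Q'_{vw}=\kappa_vc_{vw}$ for all neighbors $w$, with some $\kappa_v>0$. Comparing with (5) and using $\hat z_v\ne0$ gives $Q'_{vv}=\kappa_vQ_{vv}$. By symmetry, $\kappa_v$ is constant on connected components. Therefore $Q$ and $Q'$ have the same signature.

**Step 4: the signature.** Write the extension of each coordinate vector as a difference of support functions. Let $K$ be the sum of all polytopes used and a full-dimensional cube. For every $\varphi$, the function $\varphi+th_K$ is a support function when $t$ is large. Proposition 1(4), applied to it and $K$, simplifies to

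$$
\operatorname{MV}(\varphi,K,\mathcal P)^2\ge(\varphi^\top Q'\varphi)\operatorname{MV}(K,K,\mathcal P).
$$

The graph is nonempty by (4), so the last factor is positive by Step 2 and Proposition 1(1). Hence $Q'$ is negative semidefinite on the subspace $\operatorname{MV}(\varphi,K,\mathcal P)=0$, which has codimension at most one. ∎

Lemma 3 has two consequences. The first controls the sampler.

**Proposition 2.** *The pivot chain has spectral gap at least one.*

*Proof.* Summing all coordinates in (5) gives $h_v(Qh)_v=\mu_v$, so $h^\top Qh=Z>0$. Suppose $\sum_v\mu_vf_v=0$. Then the vector $fh=(f_vh_v)_v$ is $Q$-orthogonal to $h$, and Lemma 3 gives

$$
0\ge(fh)^\top Q(fh)=\sum_v\mu_vf_v^2-\sum_{\text{edges }vw}c_{vw}h_vh_w(f_v-f_w)^2 .
$$

After division by $Z$, this bounds the variance by the Dirichlet form of the chain. ∎

The second will control the scaling.

**Lemma 4.** *Fix $d-2$ colors and omit them from the notation. Any four further colors satisfy*

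$$
V(E_1,E_2)V(E_3,E_4)\le2V(E_1,E_3)V(E_2,E_4)+2V(E_1,E_4)V(E_2,E_3).
$$

*Proof.* First let the $d+2$ colors satisfy the assumptions of this section, with $E_1,\dots,E_4$ listed first. Put $\varphi^k=(z_v(k))_v$. By (5), $(Q\varphi^k)_v$ equals $m(v)M_k$ if $v$ misses $k$, and zero otherwise. By (4), $(\varphi^l)^\top Q\varphi^k$ equals $M_kM_lV_{kl}$ for $l\ne k$, and zero for $l=k$.

So the $4\times4$ matrix $(V_{kl})$ with zero diagonal has at most one positive eigenvalue. Its trace is zero, so its determinant is nonpositive. Put $\alpha=\sqrt{V_{12}V_{34}}$, $\beta=\sqrt{V_{13}V_{24}}$ and $\gamma=\sqrt{V_{14}V_{23}}$. The determinant equals

$$
-(\alpha+\beta+\gamma)(-\alpha+\beta+\gamma)(\alpha-\beta+\gamma)(\alpha+\beta-\gamma).
$$

Hence $\alpha\le\beta+\gamma$, and $\alpha^2\le2\beta^2+2\gamma^2$.

For arbitrary colors, replace each $C$ by $[\xi]+C*\xi$, with a separate generic $\xi$ for each, and let these vectors tend to zero. The degrees converge by Lemma 2 and multilinearity. ∎

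### 3.2 Number of pivots

Proposition 2 bounds the mixing time, whereas the cost of simulation is the number of jumps. The stationary jump rate is $R=Z^{-1}\sum_v\sum_{w\sim v}c_{vw}h_vh_w$. Let $\mathcal E$ be the event that every determinant of $d$ entries of distinct colors has absolute value in $[2^{-\Lambda},2^\Lambda]$.

**Lemma 5.** *For each fixed $\lambda$ in Procedure 1, $\mathbb E_\xi[R\,\mathbf 1_{\mathcal E}]=O(d^7\Lambda/\eta)$.*

*Proof.* Use $2h_vh_w\le h_v^2+h_w^2$ and the fact that $|\det(v\cap w)|$ is a coefficient of $z_v$. This gives

$$
R\le\frac1Z\sum_iM_i\sum_{v\text{ misses }i}\frac{m(v)\,h_v^2}{\min_{k\ne i}z_v(k)} .
$$

By (4), $\nu_{il}(v)=m(v)z_v(l)/(M_lV_{il})$ is a probability law on the vertices missing $i$, and $Z\ge M_iM_lV_{il}$. Put $y_{kl}=z_v(k)/z_v(l)$. Since $h_v\le(d+1)\max_lz_v(l)$,

$$
R\le(d+1)^2\sum_{i,k,l\text{ distinct}}\mathbb E_{\nu_{il}}\big[y_{kl}^{-1}\,\mathbf 1\{y_{kl}\le1\}\big]. \tag{6}
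$$

Fix $i,k,l$, and let $\mathcal R$ list the other $d-1$ colors. Condition on all perturbations except $\xi_l$, which fixes $V_{il}$. For each entry $a\in D_l$, the point $-a$ is uniform in a cube of side $s\ge2\eta$. A vertex $(W,a',a)$ with $a'\in D_k$ has $y_{kl}\le t$ only if $-a\in\operatorname{cone}W+[0,t]a'$.

Integrate along lines parallel to $a'$. Each meets this set in length at most $t\|a'\|_2$. The projection of the cube along $a'$ has area $s^{d-1}\|a'\|_1/\|a'\|_2$. So (3) gives

$$
\sum_Wm(W)|\det(W,a')|\,\Pr\big[-a\in\operatorname{cone}W+[0,t]a'\big]\le V([a'],\mathcal R)\,\frac{t\|a'\|_1}{2\eta}.
$$

Lemma 2 gives $m_{a'}V([a'],\mathcal R)\le V_{il}$. Also $\|a'\|_1\le3d$ and $|D_k|\le2d+8$. Summing over $a$ and $a'$ with weights $m_am_{a'}/(M_lV_{il})$ yields

$$
\mathbb E_\xi\,\nu_{il}(y_{kl}\le t)\le 3d(d+4)\,t/\eta .
$$

On $\mathcal E$ we have $y_{kl}\ge2^{-2\Lambda}$. Each of the $O(\Lambda)$ dyadic ranges of $y_{kl}$ contributes $O(d^2/\eta)$ to the expectation of a summand in (6). There are $O(d^3)$ summands. ∎

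**Proposition 3.** *Let $S\ge1$ and $\delta\in(0,1)$. Run steps 3 and 4 of Procedure 1 independently $S$ times with the same $\xi$. This can be implemented in time polynomial in the input size, $S$, $1/\eta$ and $1/\delta$. The joint law of $\xi$ and the outputs is within total variation distance $\delta$ of $\xi$ followed by $S$ independent samples from $\mu/Z$ at $\lambda=1$.*

*Proof.* Consider a matrix of $d$ entries of distinct colors. The ratio of consecutive leading principal minors is a diagonal entry plus a term independent of that entry. It has absolute value below $t$ with probability at most $t/\eta$. Thus $\Pr[|\det|<t^d]\le dt/\eta$.

By a union bound and Hadamard's inequality, some $\Lambda=\operatorname{poly}(d,\log\frac1{\eta\delta})$ gives $\Pr[\mathcal E]\ge1-\delta/4$. We also take $2^\Lambda$ larger than $d+5$ and than the number of possible vertices. Assume $\mathcal E$.

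At $\lambda=2^{-6\Lambda}$, the vertices not considered in step 3 have total $\mu$-mass at most $2^{-\Lambda}$. Each vertex considered there has at least this mass. So the starting vertex has stationary probability at least $1/(2d+5)$.

For all values of $\lambda$ used, the least stationary probability is $p_{\min}\ge2^{-O(d\Lambda)}$. By Proposition 2, the law after time $t^*$ has pointwise relative error at most $e^{-t^*}/p_{\min}$. Choose $t^*=O(d\Lambda+\log(S/\delta))$ to make this at most $\delta/(4S)$.

An update of $\lambda$ multiplies each $\mu_v$ by a factor in $[1,e]$. Hence each of the $O(d\Lambda)$ stages starts from a law bounded pointwise by $O(d)$ times its stationary law. The chain preserves this bound, so the stage makes $O(dt^*R)$ jumps in expectation. By Lemma 5 and Markov's inequality, a polynomial cap on the total number of jumps adds at most $\delta/4$ to the error.

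Finally, on $\mathcal E$ all rates lie between $2^{-O(\Lambda)}$ and $2^{O(\Lambda)}$. Truncating $\xi$ to polynomially many bits preserves the graph and changes the rates by an exponentially small relative error. Simulating the holding times and choices to polynomial precision therefore adds at most $\delta/4$. Each jump requires polynomial-time rational linear algebra. ∎

## 4 Finding Exact Solutions by Lazy Scaling

We now solve the cone form of (1). The input is a target $b\in\mathbb Z^d$ and unit-weight integer colors $C_1,\dots,C_d$, each with at most $d+1$ entries, that have at least one basis. The task is to find a basis $B$ with $b\in\operatorname{cone}B$.

Let $u=(1,\dots,1)$. For $\theta>0$, put $C_i(\theta)=C_i+[\theta e_i]$, and call the two new entries *artificial*. For any $d$ colors of positive degree, define

$$
N_i(y)=\frac{V(C_1,\dots,C_{i-1},[y],C_{i+1},\dots,C_d)}{V(C_1,\dots,C_d)}.
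$$

Applying one invertible linear map to all entries and to $y$ leaves $N_i(y)$ unchanged. Multiplying the vectors of each color $j$ by $\sigma_j>0$ divides $N_i(y)$ by $\sigma_i$. The algorithm maintains $\sigma_i$ as an approximation to $N_i(u)$.

To *normalize*, multiply the vectors of $C_i(\theta)$ by $\sigma_i$. Start with the coordinate system $(\sigma_i\theta e_i)_i$. While $u$ or some entry has a coordinate of absolute value above $2$, exchange it for the corresponding coordinate vector. Each exchange more than doubles the absolute determinant, so this takes polynomial time. Rewrite all entries, $u$ and $b$ in the final coordinates.

In a normalized instance, $u$ and all entries lie in $[-2,2]^d$, and each $e_l$ is either $u$ or an entry. We call the instance *well scaled* if $\frac14\le N_i(u)\le4$ for all $i$.

Let $r\ge d$ be an integer bounding the Euclidean norms of the input entries. Set

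$$
\Delta=((d+3)r)^d,\qquad\tau=\frac1{256d^2},\qquad\eta=\frac{\tau^2}{240(d+3)},\qquad H=\frac{18(d+5)^4}{\tau^2}.
$$

> **Algorithm 1: Colorful Pivoting with Lazy Scaling**
>
> 1. Set $\theta=8\Delta$ and $\sigma_i=1/\theta$ for all $i$.
> 2. While $\theta>1/(8\Delta)$:
>    - Normalize. Sample vertices by Procedure 1, with $C_{d+1}=[u]$.
>    - For $l\le d+1$, let $Y_l$ be the sample mean of $\mathbf 1\{v\text{ misses }d+2\}\,z_v(l)/h_v$.
>    - Put $\widehat N_i=(Y_i/M_i)/(Y_{d+1}/M_{d+1})$. Multiply $\sigma_i$ by $2^k$, where $k$ is the integer nearest to $\log_2\widehat N_i$.
>    - Set $\theta\leftarrow(1-\frac1{2d})\theta$.
> 3. Normalize and sample one vertex in the same way. Fail unless it consists of $-\xi_{d+2}$ and entries $a_i\pm\xi_i$ with $a_i\in C_i$, $i\le d$. Let $x>0$ express $\xi_{d+2}$ in these $d$ entries. Put $B=(a_1,\dots,a_d)$ and $q=Bx$.
> 4. Apply Procedure 2 to $(B,q)$. Return the corresponding input vectors if they solve the problem, and fail otherwise.

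### 4.1 Lazy update of the scaling

In Lemmas 6–9, the symbols $C_i,u,N_i$ and $V=V(C_1,\dots,C_d)$ refer to a well-scaled normalized instance. We first show that control in the single direction $u$ gives control in every coordinate direction.

**Lemma 6.** *$N_i(e_l)\le64$ for all $i,l$.*

*Proof.* Let $a\in C_j$. If $j=i$, then $N_i(a)\le1$ by Lemma 2. Otherwise, omit the colors other than $i,j$ from the notation. Lemma 4 and $[a]\preceq C_j$ give

$$
\begin{aligned}
V([a],C_j)V(C_i,[u])&\le2V([a],C_i)V(C_j,[u])+2V([a],[u])V(C_j,C_i)\\
&\le4V\cdot V(C_j,[u]).
\end{aligned}
$$

Thus $N_i(a)N_j(u)\le4N_i(u)$, so $N_i(a)\le64$. Each $e_l$ is an entry or $u$. ∎

The next lemma shows that radius $\eta$ is a valid trust region.

**Lemma 7.** *For the colors of Procedure 1 at $\lambda=1$, and each $i\le d$,*

$$
V\le V_{d+1,d+2}\le1.1V,\qquad N_i(u)V\le V_{i,d+2}\le1.1N_i(u)V,\qquad Z\le HV .
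$$

*Proof.* Put $f(t)=V(C_1+tG,\dots,C_d+tG)$. Apply Lemma 4 to $C_i+tG$, $C_k+tG$, $G$, $G$, and sum over ordered pairs $i\neq k$. This gives $ff''\le4(f')^2$, so $f^{-3}$ is convex on $t\ge0$. By Lemma 6, $f'(0)\le64d^2V$. Hence

$$
f(\tau)^{-3}\ge V^{-3}(1-192d^2\tau)=V^{-3}/4,
$$

and $f(\tau)\le2V$.

Put $\zeta=\tau/240$. Lemma 2 gives $C_i\preceq D_i\preceq C_i+\zeta\tau G$ for $i\le d+1$, which proves the lower bounds. The polynomial $f$ has nonnegative coefficients, so $V_{d+1,d+2}\le f(\zeta\tau)\le(1+\zeta)V$.

Define $f_i$ like $f$, with $[u]$ in place of $C_i$. Since $[u]+\tau G\preceq3G\preceq\frac3\tau(C_i+\tau G)$, we have $f_i(\tau)\le6V/\tau$. Therefore

$$
V_{i,d+2}\le f_i(\zeta\tau)\le f_i(0)+\zeta f_i(\tau)\le N_i(u)V+V/40\le1.1N_i(u)V.
$$

Both $D_{d+1}$ and $D_{d+2}$ are $\preceq3G$, so every $V_{kl}$ is at most $(3/\tau)^2f(\tau)$. Now (4) and $M_k\le d+5$ give $Z\le HV$. ∎

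**Proposition 4.** *With polynomially many samples per iteration, and with probability at least $1/2$, the loop in Algorithm 1 takes $\operatorname{poly}(L)$ time and every normalized instance, including that of step 3, is well scaled.*

*Proof.* For the unscaled colors $C_i(\theta)$, the numerator and denominator of $N_i(u)$ are monic polynomials in $\theta$ of degrees $d-1$ and $d$. Their coefficients are nonnegative and, by Hadamard's inequality, sum to at most $\Delta$. So the initial $\sigma_i$ is within a factor $9/8$ of $N_i(u)$.

Suppose the current instance is well scaled. The samples defining $Y_l$ lie in $[0,1]$. By (4) and Lemma 7, their stationary mean is

$$
2M_lV_{l,d+2}/Z\ge1/H .
$$

By Proposition 3 and Hoeffding's inequality, polynomially many samples estimate all these means within a factor $1.1$, with any prescribed inverse-polynomial failure probability. Lemma 7 then puts $\widehat N_i$ within a factor $1.1^3<\sqrt2$ of the normalized $N_i(u)$. After its update, $\sigma_i$ is correct within a factor $2$.

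Updating $\theta$ multiplies each of the two polynomials by a factor in $[\frac12,1]$. The outdated $\sigma_i$ is thus still correct within a factor $4$, and the next instance is well scaled. There are $O(d\log\Delta)$ iterations, so a union bound applies. Each normalization starts from the input and from $\theta,\sigma$, all of which have polynomial bit size. ∎

### 4.2 Descent to the target

Multiply $b$ by a positive scalar so that $\|b\|_\infty\le\frac12$. Let $K_0=[-\rho,\rho]^d$, where $\rho=1-\frac1{2d}$. By Cramer's rule, there is $T=\operatorname{poly}(L)$ such that any basis cone within $\ell_\infty$-distance $2^{1-T}$ of $b$ contains $b$.

> **Procedure 2: Descent**
>
> *Input:* a basis $B$ and a point $q\in K_0\cap\operatorname{cone}B$. Fail on any other input.
>
> Set $K=K_0$. Repeat $T$ times, for $l=1,\dots,d$:
>
> 1. Halve $K$ along coordinate $l$, keeping a half that contains $b$.
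> 2. Move $q_l$ continuously to a new uniform value in the retained interval.
> 3. Whenever $q$ leaves $\operatorname{cone}B$ through a wall $W$ missing color $i$, replace the entry of color $i$. Choose among the $a\in C_i$ on the side being entered, with probability proportional to $|\det(W,a)|$.

The final cone contains $b$. For generic $q$, let $\pi_q(B)=|\det B|/V$ on the bases whose cones contain $q$. Let $\Pi$ be the law of $(B,q)$ when $q$ is uniform in $K_0$ and $B\sim\pi_q$.

**Lemma 8.** *Start Procedure 2 from $\Pi$. Given the path of $q$, the basis has law $\pi_q$ at each generic point of the path. The expected number of pivots is $O(d^{9/2}T)$.*

*Proof.* Almost surely the path meets wall hyperplanes as in the proof of Lemma 1. The determinants $\det(W,a)$, $a\in C_i$, sum to zero. So the probability arriving at a crossed wall $W$ is

$$
\frac1{2V}\sum_{a\in C_i}|\det(W,a)|\le\frac{(d+3)\sqrt d}{V}\operatorname{vol}(W), \tag{7}
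$$

where $\operatorname{vol}(W)$ is the $(d-1)$-volume of the parallelepiped spanned by $W$. Step 3 gives each basis on the far side exactly the probability $|\det(W,a)|/V$. This proves the first claim.

Before a move, $q$ is uniform in a box $K$ whose sides lie in some interval $[s,2s]$. Let $\alpha_W$ be the area of $K\cap\operatorname{cone}W$, and let $\alpha_{W,l}$ be the area of its projection along $e_l$. The move crosses $W$ with probability at most $2s\alpha_W/\operatorname{vol}(K)$.

If $n$ is a unit normal of $W$, then $|\det(W,e_l)|=\operatorname{vol}(W)|n_l|$ and $\alpha_{W,l}=\alpha_W|n_l|$. Summing over the walls that miss $i$, we obtain from (3) and Lemma 6

$$
\sum_W\operatorname{vol}(W)\alpha_W=\sum_l\sum_W|\det(W,e_l)|\,\alpha_{W,l}\le64dV\,\frac{\operatorname{vol}(K)}s .
$$

Combine this with (7) and sum over $i$. Each of the $dT$ moves makes $O(d^{7/2})$ pivots in expectation. ∎

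It remains to compare $\Pi$ with the starting pair that Algorithm 1 produces.

**Lemma 9.** *Let $\mathcal G$ be the set of pairs with $\|B^{-1}q\|_1\le1/(2d\eta)$. Then $\Pi(\mathcal G)\ge7/8$. If the vertex in step 3 of Algorithm 1 has law $\mu/Z$ given $\xi$, then that step produces a pair in any measurable $\mathcal S\subseteq\mathcal G$ with probability at least $(2/H)\Pi(\mathcal S)$.*

*Proof.* Fix a generic $q\in K_0$. Write $x=B^{-1}q$ and $B=(W,a)$ with $a\in C_i$. Then $x_i|\det B|=|\det(W,q)|$, and $-a$ is interior to $\operatorname{cone}(W,-q)$. Lemma 1, applied at $-a$ for each $a\in C_i$, gives

$$
\mathbb E_{\pi_q}x_i\le(d+3)N_i(q)\le64d(d+3),
$$

where the last step uses Lemmas 2 and 6. Markov's inequality proves the first claim.

Fix $\xi_1,\dots,\xi_{d+1}$. For signs $s\in\{\pm1\}^d$, put $B_s=(a_i+s_i\xi_i)_{i\le d}$. For a pair in $\mathcal G$, we have $\|B_sx-q\|_\infty\le\frac1{2d}$, so $B_sx\in[-1,1]^d$.

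Step 3 produces $(B,x)$ if $\xi_{d+2}=B_sx$ and the vertex is $(B_s,-\xi_{d+2})$. This vertex has $m(v)=2^{-d}$ and $h_v\ge|\det B_s|$, and its missing color has total weight $4$. The vector $\xi_{d+2}$ has density $2^{-d}$, and the change of variables has Jacobian $|\det B_s|$. Using $Z\le HV$, the density of $(B,x)$ is at least

$$
\sum_s2^{-d}|\det B_s|\cdot\frac{4\cdot2^{-d}|\det B_s|}{HV}\ \ge\ \frac{4\cdot2^{-d}(\det B)^2}{HV}.
$$

The inequality is Jensen's, because the average of $\det B_s$ over $s$ is $\det B$. Under $\Pi$, the density of $(B,x)$ is $(\det B)^2/(V(2\rho)^d)\le2\cdot2^{-d}(\det B)^2/V$. ∎

Combining these estimates solves the cone form.

**Theorem 1.** *A basis $B$ of $C_1,\dots,C_d$ with $b\in\operatorname{cone}B$ can be found by a Las Vegas algorithm in expected time $\operatorname{poly}(L)$.*

*Proof.* Condition on the event of Proposition 4, and first start the descent from $\Pi$. Each of the following conditions fails with probability at most $1/8$.

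- The starting pair lies in $\mathcal G$, by Lemma 9.
- The number of pivots is at most eight times the bound in Lemma 8.
- The final basis has no artificial entry. Indeed, $\pi_q$ is unaffected by normalization. In the original coordinates, the degree is at least $1$ by integrality, and the bases with an artificial entry have total absolute determinant at most $\theta\Delta\le1/8$.
- The pivots are unaffected by errors of size $2^{-\operatorname{poly}(L)}$ in the starting point and the coordinates drawn. Indeed, the crossings and their order are determined by the signs of $2^{\operatorname{poly}(L)}$ fixed nonzero linear forms with coefficients of polynomial bit size. Each variable is uniform on an interval of length at least $2^{-T}$, so a union bound keeps all these forms above $2^{-\operatorname{poly}(L)}$ in absolute value.

All four hold with probability at least $1/2$. By Lemma 9, steps 3 and 4 with an exact sampler therefore succeed with probability at least $1/H$. Proposition 3 with $\delta=1/(4H)$, and polynomial precision in the descent, reduce this by at most $1/(2H)$.

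Thus Algorithm 1, stopped after polynomial time, succeeds with probability at least $1/(4H)$. We verify its output in exact arithmetic and restart on failure. The expected number of runs is at most $4H=O(d^8)$. ∎

### 4.3 Colorful Carathéodory, Tverberg partitions and centerpoints

**Theorem 2.** *There are Las Vegas algorithms with expected running time polynomial in the input bit size that*

1. *solve problem (1);*
2. *given $n$ points in $\mathbb Q^d$, partition them into $\lceil n/(d+1)\rceil$ parts and return a point in the convex hull of every part. This point is a centerpoint.*

*Proof.* For the first claim, use linear programming to find a minimal positively dependent subset of each $S_i$. If one of them is $\{0\}$, we are done. Otherwise, multiply the vectors by their coefficients to obtain unit-weight colors.

Call a set of colors *independent* if it has a linearly independent transversal. This can be tested in polynomial time by matroid intersection [23]. The set of all $d+1$ colors is dependent, so successive deletions give a minimal dependent set $I$.

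Rado's theorem [23] states that a set of colors is independent exactly when, for every $j$, any $j$ of them span dimension at least $j$. By minimality, the colors in $I$ span a space of dimension $k=|I|-1$, and any $k$ of them have a basis there. Each has at most $k+1$ entries.

Choose a color in $I$ and an entry $a$ of it. Pass to coordinates on this space and clear denominators. Apply Theorem 1 to the other $k$ colors with $b=-a$, or choose by sign if $k=1$. We obtain $a+Bx=0$ with $x\ge0$. Undoing the positive scalings and choosing arbitrary points from the unused sets solves (1).

For the second claim we use Sarkaria's reduction. Let $p=\lceil n/(d+1)\rceil$, and assume $p\ge2$, as $p=1$ is trivial. Take $(p-1)(d+1)+1\le n$ of the points $x_i$. Let $y_1,\dots,y_{p-1}$ be the unit vectors of $\mathbb R^{p-1}$, and put $y_p=-\sum_{j<p}y_j$. The sets

$$
S_i=\{(x_i,1)\otimes y_j:\ j\le p\}
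$$

form an instance of (1) in dimension $(p-1)(d+1)$. A solution gives labels $j(i)$ and convex coefficients $\alpha_i$ with $\sum_i\alpha_i(x_i,1)\otimes y_{j(i)}=0$.

Every linear relation among the $y_j$ has equal coefficients. So $\sum_{i:j(i)=j}\alpha_i(x_i,1)$ is the same vector for all $j$, with last coordinate $1/p$. Multiplying its first $d$ coordinates by $p$ gives a point in all $p$ convex hulls. Assign the remaining points arbitrarily. A closed halfspace containing this point contains a member of every part, so the point is a centerpoint. ∎

## 5 Conclusion

We showed that colorful Carathéodory simplices, Tverberg partitions and centerpoints can be computed exactly in randomized polynomial time in arbitrary dimension. One signature bound, derived from the Alexandrov–Fenchel inequality, makes the pivot chain mix and makes a lazily maintained scaling sufficient. The results are theoretical, and we report no experiments.

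Several questions remain:

- Can the algorithm be derandomized? Randomness is used both to perturb the instance and to estimate the scales.
- Is there a strongly polynomial algorithm? The lengths of the annealing schedule and of the descent depend on the bit size.
- Can the exponents be reduced enough for practical use, for example by exploiting the tensor structure of Tverberg instances?
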